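\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}

\title{Hidden symmetries of boundary and scattering data at fixed energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that hidden symmetries can be observed at a single energy. On any smooth compact connected riemannian manifold of dimension at least three, a differential operator that commutes with the Dirichlet-to-Neumann map, even on a small part of the boundary only, is the trace of a symmetry operator of the equation defined throughout the manifold. With full data, the symmetry algebra of the Cauchy data is isomorphic to that of the equation. The same argument determines the kernel of the linearized Calder\'on problem for perturbations of arbitrary order on an arbitrary smooth background. For manifolds with asymptotically hyperbolic St\"ackel ends, we deduce that the angular operators extend to the whole manifold as soon as the scattering matrix at one energy does not mix the generalized harmonics. The main tool is a weighted $L^2$ estimate for a pair of commuting Laplacians on a negatively curved manifold.
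\end{abstract}

\section{Introduction and statement of the main results}

The inverse scattering results at fixed energy for rotating black holes \cite{DN}, Liouville surfaces \cite{DKN1} and St\"ackel manifolds \cite{Go}, and their counterpart for the Calder\'on problem \cite{DKN2}, all start from the same fact. The equation has hidden symmetries, given by differential operators which need not come from isometries. These operators commute with the data, which therefore split into one-dimensional pieces. In these works the hidden symmetries are an assumption on the unknown manifold. We ask whether they can be read from the measurements:
\begin{center}
\emph{If the data at a fixed energy commute with a differential operator,\\ must this operator come from a hidden symmetry of the manifold?}
\end{center}
For a Killing field of the boundary, one can try to compare the metric with its transform under the flow and apply a uniqueness theorem. An operator of higher order generates no transformation of the manifold, so there is no second metric to compare with. We prove that the answer is nevertheless positive for the Dirichlet-to-Neumann (DN) map, for operators of every order and for all smooth metrics in dimension $n\geq3$.

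\subsection{Review of symmetry operators}

Let $P=\Delta_g+q$ with $q$ smooth and real; a constant $q$ gives the Helmholtz equation. By a \emph{solution} we mean a solution of $Pu=0$. Differential operators have smooth coefficients. We write $R_1\equiv R_2$ if $R_1-R_2=R'P$ for some differential operator $R'$.

A \emph{symmetry operator} is a differential operator $D$ with $PD\equiv0$. Modulo $\equiv$, these operators form the \emph{symmetry algebra} of $P$. We refer to \cite{Ea} for the flat Laplacian and to \cite{KM} for the link with separation of variables. The Poisson bracket of the principal symbol of $D$ with $|\xi|_g^2$ is divisible by $|\xi|_g^2$. This says that the trace-free part of the symbol is a conformal Killing tensor. We shall use the following theorem (see \cite{DS}).
\begin{itemize}
\item[(CK)] On a connected manifold of dimension $n\geq3$, a trace-free conformal Killing tensor which vanishes on a non-empty open set vanishes identically.
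\end{itemize}

\subsection{Description of the framework and boundary results}

Let $(M,g)$ be a smooth compact connected riemannian manifold of dimension $n\geq3$, with interior $M^\circ$ and non-empty boundary. We assume that $0$ is not a Dirichlet eigenvalue of $P$. Let $u_f$ be the solution with boundary value $f$, let $\nu$ be the inner unit normal, and put
\[ \Lambda f=\partial_\nu u_f|_{\partial M},\qquad \cC u=(u,\partial_\nu u)|_{\partial M}. \]
For a differential operator $D$, the equation allows us to eliminate the normal derivatives of order at least two from $D$ and $\partial_\nu D$. This gives a $2\times2$ matrix $\mathbf A_D$ of differential operators on $\partial M$, the \emph{trace} of $D$, such that $\cC Du=\mathbf A_D\,\cC u$ for all solutions. Throughout, $\Gamma\subset\partial M$ is an arbitrary non-empty open set.

\begin{theorem}\label{main}
\begin{enumerate}
\item Let $A,B$ be differential operators of order at most $m$ on $\partial M$ such that
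\[ \Lambda Af=B\Lambda f\quad\textrm{on }\Gamma,\qquad\forall f\in C_c^\infty(\Gamma). \]
Then there is a symmetry operator $D$ of order at most $m$ on $M^\circ\cup\Gamma$, unique modulo $\equiv$, such that
\[ Du_f=u_{Af},\qquad\forall f\in C_c^\infty(\Gamma). \]
If $A$ has order exactly $m\geq1$ somewhere on $\Gamma$, then $M^\circ$ carries a non-zero trace-free conformal Killing tensor of rank $m$. Commuting operators $A$ give symmetry operators which commute modulo $\equiv$.
\item The trace is an isomorphism from the symmetry algebra of $P$ on $M$ onto the algebra of all $2\times2$ matrices of differential operators on $\partial M$ which preserve the graph of $\Lambda$.
\end{enumerate}
\end{theorem}

In particular, suppose that some open subset of $M$, however small and however far from the boundary, has no non-zero trace-free conformal Killing tensor of positive rank. Then, by (CK), $\Lambda$ commutes with no differential operator of positive order.

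Our second result describes the perturbations $P+\epsilon Q$ which are invisible to first order in $\epsilon$.

\begin{theorem}\label{lin}
Let $Q$ be a differential operator of order at most $m+1$ on $M$, where $m\geq0$, such that
\[ \int_M(Qu_f)\,u_h\,dV_g=0,\qquad\forall f,h\in C_c^\infty(\Gamma). \]
Then $Q=PD+D'P$ on $M^\circ\cup\Gamma$, where $D,D'$ are differential operators of order at most $m$ and $\mathbf A_D=0$ on $\Gamma$.
\end{theorem}

For $\Gamma=\partial M$ the converse follows from Green's formula, so this is exactly the kernel of the linearized problem.

\subsection{Scattering operator and St\"ackel ends}

Let $(\mathcal M,g_0)$, $\mathcal M=(0,\ell)\times\mathbb T^2$, be an asymptotically hyperbolic St\"ackel manifold satisfying the Robertson condition, as in \cite{Go}, and fix a real $\lambda\neq0$. It is shown in \cite[Section 2]{Go} that
\begin{equation}\label{sep}
(g_0)_{11}\,(-\Delta_{g_0}-1-\lambda^2)=A_1+s_{12}(x^1)L+s_{13}(x^1)H,
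\end{equation}
where $A_1$ acts in the radial variable $x^1$, and $H,L$ are commuting selfadjoint elliptic operators of order two on $\mathbb T^2$.

Let $(\mathcal N,g)$ be any connected complete manifold which coincides outside a compact set with the two ends of $(\mathcal M,g_0)$, and let $V\in C_c^\infty(\mathcal N)$ be real. The scattering matrix $S(\lambda)$ of $P=\Delta_g+1+\lambda^2-V$ maps the incoming coefficients of a solution at the two ends to the outgoing ones (see \cite{IK,Go}). The operators $H$ and $L$ act diagonally on these coefficients.

\begin{theorem}\label{scat}
\begin{enumerate}
\item If $S(\lambda)$ commutes with $H$, then $H$ extends from a neighbourhood of infinity to a second order symmetry operator of $P$ on $\mathcal N$. The same holds for $L$. If $S(\lambda)$ commutes with both, the extensions commute modulo $\equiv$.
\item If $(\mathcal N,g)=(\mathcal M,g_0)$, then $S(\lambda)$ commutes with $H$ if and only if $(g_0)_{11}V$ depends only on $x^1$, in which case the equation separates.
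\end{enumerate}
\end{theorem}

\begin{remark}
For a general metric we obtain commuting symmetry operators. We do not claim that they define separable coordinates, which requires further conditions (see \cite{KM}). Nor do we treat asymptotically hyperbolic ends without symmetry.
\end{remark}

Let us compare these statements with earlier work. Uniqueness in the smooth anisotropic Calder\'on problem was recently announced by OpenAI \cite{OAI}, and uniqueness of a smooth potential on a given manifold by Chen, Jiang, Liu and Tao \cite{CJLT}. These theorems compare two equations, and their statements give no information on symmetries of higher order. We do not use them. As far as we know, however, the general strategy of continuing a separately harmonic Green kernel and concentrating it on the diagonal should be credited to \cite{OAI}.

The linearized problem goes back to Calder\'on \cite{Ca}, and was studied for metrics by Sharafutdinov \cite{Sh}. Perturbations of higher order of Euclidean polyharmonic operators were considered by Sahoo and Salo \cite{SS}, and analytic backgrounds by Busch, Liimatainen and Uhlmann \cite{BLU}. When $Q$ is a variation of the potential or of the metric, Theorem \ref{lin} is an infinitesimal form of the uniqueness theorems. Its point is that the order is arbitrary and the background is only smooth.

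Finally, Girouard, Karpukhin, Levitin and Polterovich \cite{GKLP} studied when the DN map commutes with the boundary Laplacian. For Euclidean domains with connected boundary in dimension at least three, this happens only for balls. By Theorem \ref{main}, on a general manifold it happens exactly when $\mathrm{diag}(\Delta_{\partial M},\Delta_{\partial M})$ is the trace of a symmetry operator.

\subsection{Overview of the proof}

The map $u_f\mapsto u_{Af}$ is defined everywhere in $M$. We must prove that it is local and of finite order.\\

\noindent\underline{Step 1:} A symbolic computation shows that this map agrees with a differential operator to infinite order on $\Gamma$. After subtracting this operator and enlarging $M$, we obtain a map which vanishes on an open set (Section \ref{res}).\\

\noindent\underline{Step 2:} We consider a point on the frontier of the region where the map is differential, and apply the map to the Green function. The resulting kernel $K(x,y)$ solves an elliptic equation in each variable. Two lemmas of Hartogs type (Section \ref{har}) continue it up to the diagonal.\\

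\noindent\underline{Step 3:} At this stage the map could still have infinite order. We apply a weighted estimate (Section \ref{est}) in conformal metrics which magnify a neighbourhood of the frontier point. The constant does not depend on the magnification, and this forces $K$ to have a pole of finite order.\\

Steps 2 and 3 are carried out in Section \ref{int}. Since $P$ is real, we work with real-valued functions.

\section{Continuation of separately harmonic functions}\label{har}

We call $K(x,y)$ a \emph{bisolution} if $P_xK=P_yK=0$. Unique continuation holds in each variable and, since $P_x+P_y$ is elliptic, jointly. The identity
\begin{equation}\label{conf}
e^{-\frac{n+2}2\psi}Pe^{\frac{n-2}2\psi}=\Delta_{e^{2\psi}g}+\tilde q
\end{equation}
lets us replace $g$ by any conformal metric. We use two classical facts (see \cite[Chapter 8]{Ho1} and \cite{ARRV}).
\begin{itemize}
\item[(C)] Suppose that at some point $d\varpi\neq0$ and $\Hess\varpi$ has positive trace on every $2$-plane containing $\nabla\varpi$. Then on a small ball around this point, $\|e^{\tau\varpi}v\|\leq C\|e^{\tau\varpi}Pv\|$ for $v\in H^2_0$ and $\tau$ large.
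\item[(S)] If $U$ is connected and $\omega,U'\Subset U$ are open and non-empty, there is $\theta\in(0,1)$ such that solutions satisfy $\sup_{U'}|u|\leq C\|u\|_{L^2(\omega)}^\theta\|u\|_{L^2(U)}^{1-\theta}$. For small concentric balls, $\theta$ can be taken arbitrarily close to $1$ if the radii of $\omega$ and $U'$ are close enough to a fixed radius smaller than that of $U$.
\end{itemize}
The first lemma uses the method of doubly orthogonal bases from complex analysis \cite{Za}.

\begin{lemma}\label{cross}
Let $O_1$ be a ball, $p\in\partial O_1$, $V$ a small ball centred at $p$, and $U$ a connected open set meeting $O_1$. Let $K$ be a bisolution on
\[ \big(U\times(V\cap O_1)\big)\cup\big((U\cap O_1)\times V\big). \]
For each $U'\Subset U$ there is a ball $V'$ centred at $p$ such that $K$ extends as a bisolution to $U'\times V'$.
\end{lemma}

\begin{proof}
Choose a connected $U''$ with $U'\Subset U''\Subset U$ and a ball $\omega\Subset U''\cap O_1$. The restriction map from the solutions in $L^2(U'')$ to $L^2(\omega)$ is injective and factors through every $H^k(\omega)$. Hence these solutions have an orthonormal basis $(e_j)$ which is orthogonal in $L^2(\omega)$, and the norms $s_j=\|e_j\|_{L^2(\omega)}>0$ decrease rapidly. By (S), $|e_j|\leq Cs_j^\theta$ on $U'$.

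The functions $c_j(y)=s_j^{-2}\int_\omega K(x,y)e_j(x)\,dx$ are solutions in $V$, locally bounded by $C/s_j$. On $V\cap O_1$ they equal $\int_{U''}Ke_j\,dx$, so they are locally bounded there uniformly in $j$. Take a small ball in $V\cap O_1$ with $p$ on its boundary, and apply (S) to radii slightly below and slightly above its radius. We obtain $|c_j|\leq Cs_j^{-\theta/2}$ on a ball $V'$ around $p$. Thus $\sum e_j(x)c_j(y)$ converges uniformly on $U'\times V'$. The sum equals $K$ for $y\in O_1$, and then for $x\in O_1$ by unique continuation in $y$.
\end{proof}

\begin{lemma}\label{hartogs}
Let $X$ be complete and simply connected, with negative sectional curvature and distance $d$. Let $z_0\in X\times X$ and $d(z_0)=t>0$. A bisolution defined near $z_0$ in $\{d>t\}$ extends to a neighbourhood of $z_0$.
\end{lemma}

\begin{proof}
Split the components of a tangent vector $v=(v_1,v_2)$ at $z_0$ into their parts parallel and orthogonal to the geodesic. By the second variation formula, $\Hess d(v,v)\geq3c|v^\perp|^2$ with $c>0$. Choose $\Phi(x,y)=\varpi_1(x)+\varpi_2(y)$ with the same $1$-jet as $d-t$ at $z_0$ and
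\[ \Hess\varpi_i(v_i,v_i)=2c|v_i^\perp|^2-c|v_i^\parallel|^2. \]
Then (C) holds for $\varpi_i$ on a small ball $B_i$, and $d-t\geq\Phi+c'|z-z_0|^2$ on $B_1\times B_2$.

Let $\chi\in C_c^\infty(B_1\times B_2)$ equal $1$ near $z_0$. Let $\eta$ be smooth, equal to $0$ for $d-t\leq\delta/2$ and to $1$ for $d-t\geq\delta$. The functions $f=\chi P_x(\eta K)$ and $f'=\chi P_y(\eta K)$ are supported in $\{\Phi\leq\delta\}$. The function $h=P_yf-P_xf'$ is supported in $\supp d\chi\cap\{d-t\leq\delta\}$, hence in $\{\Phi\leq-\delta\}$ for small $\delta$.

Let $\Pi$ be the orthogonal projection of $L^2(B_1,e^{2\tau\varpi_1})$ onto $PH_0^2(B_1)$, and let $R=P^{-1}\Pi$. By (C), $R$ is bounded uniformly in $\tau$. Both operators act in $x$ and commute with $P_y$. Put $F_\tau=Rf$. Then
\[ P_yF_\tau-f'=Rh,\qquad P_y(f-P_xF_\tau)=(1-\Pi)h. \]
Using (C) in the variable $y$ for the second identity, we get
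\[ \|e^{\tau\Phi}(P_xF_\tau-f)\|+\|e^{\tau\Phi}(P_yF_\tau-f')\|\leq Ce^{-\tau\delta}. \]
By (C) in $x$, $\|e^{\tau\Phi}(F_{\tau+1}-F_\tau)\|\leq Ce^{-\tau\delta}$. So, along integers $\tau$, $F_\tau$ converges locally in $\{\Phi>-\delta\}$ to a solution of $P_xF=f$, $P_yF=f'$. Since $\|e^{\tau\Phi}F_\tau\|\leq Ce^{\tau\delta}$, we have $F=0$ on $\{\Phi>\delta\}$.

Thus $\eta K-F$ is a bisolution where $\chi=1$ and $\Phi>-\delta$, and it equals $K$ where $\Phi>\delta$. For small $\delta$, unique continuation shows that it equals $K$ on $\{d>t\}$ near $z_0$.
\end{proof}

\section{A weighted estimate near the diagonal}\label{est}

In this Section, $X$ is complete and simply connected of dimension $n\geq3$. Its curvature tensor $\mathrm{Rm}$ and the potential $q$ are bounded with all their derivatives. We assume that there are a function $\rho$, with $0<\inf\rho\leq\sup\rho\leq\rho_0$, and a vector field $\Xi$ such that
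\begin{equation}\tag{H}\label{H}
\begin{cases}
\mathrm{sec}\leq-\rho^2,\qquad|\nabla\rho|\leq\rho^{3/2},\\
|\mathrm{Rm}|+|q|\leq\rho^{7/4},\qquad|\nabla^j\mathrm{Rm}|\leq\rho^{5/2}\quad(1\leq j\leq10),\\
|\Xi|\leq\rho^{3/4},\qquad\dv\Xi\geq|\Xi|^2+\rho^2.
\end{cases}
\end{equation}
Put $\sigma=d(x,y)^2/2$ and $\cT=\{\sigma<2\}\subset X\times X$. On $\cT$ we write $\rho=\rho(y)$, which is comparable to $\rho(x)$. Norms are those of $L^2(\cT)$.

\begin{prop}\label{key}
There are $\rho_0,C>0$, depending only on $n$, with the following property. Assume (\ref{H}), let $K_1,K_2\in C_c^\infty(\{\sigma<1/2\})$, and put $h=P_xK_1+P_yK_2$. Then there is $K'\in L^2(\cT)$ such that $K'-K_2$ lies in the closure of $P_xC_c^\infty(\cT)$ and
\[ \|\rho K'\|\leq C\|h\|+1. \]
\end{prop}

The size of $K_1$ and $K_2$ does not appear in the bound. The proof is modelled on H\"ormander's $L^2$ method \cite{Ho2}, with $(P_x,P_y)$ in place of $\bar\partial$.

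\subsection{Geometry of the tube and choice of the weight}

We identify $T_xX$ and $T_yX$ by parallel transport. The second variation formula gives
\begin{equation}\label{hess}
\Hess\sigma(v,v)=|v_1-v_2|^2+\mathcal R(v,v),\qquad c\rho^2\sigma|v^\perp|^2\leq\mathcal R(v,v)\leq C\rho^{7/4}\sigma|v^\perp|^2.
\end{equation}
Let $J(v_1,v_2)=(v_1,-v_2)$. We have $|\nabla\sigma|^2=4\sigma$, $\langle J\nabla\sigma,\nabla\sigma\rangle=0$, $\Hess\sigma(\nabla\sigma,\cdot)=2d\sigma$ and $\Hess\sigma(J\nabla\sigma,\cdot)=0$. Set
\[ \Delta=\Delta_x+\Delta_y,\quad\Box=\Delta_x-\Delta_y,\quad Y=\nabla\sigma\cdot\nabla,\quad Z=J\nabla\sigma\cdot\nabla+\tfrac12\Box\sigma. \]
The operator $Z$ is skew-adjoint and commutes with functions of $\sigma$. By (\ref{hess}), $\Delta\sigma\geq2n$.

In normal coordinates on a ball of radius $10$, the metric equals its second order Taylor polynomial up to $O(\rho^{5/2})$ in $C^8$. Expanding to first order in the curvature at the centre, both $\Delta_x\sigma$ and $\Delta_y\sigma$ equal $n-\frac13\mathrm{Ric}(x-y,x-y)$ up to $O(\rho^{5/2})$ in $C^2$. Hence, with two derivatives,
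\begin{equation}\label{box}
\Box\sigma=O(\rho^{5/2}),\qquad\Delta\sigma=2n+O(\rho^{7/4}).
\end{equation}
A real symmetric second order operator is determined by its principal part and its value on $1$. This gives
\begin{align}
[\Box,Z]&=2\dv\big(J(\Hess\sigma)J\nabla\,\cdot\big)+\tfrac12\Box^2\sigma,\label{c1}\\
[\Delta,Z]&=2\Box+\mathcal E,\qquad\mathcal E=\dv(E\nabla\,\cdot)+\tfrac12\Delta\Box\sigma,\quad E=\mathcal RJ+J\mathcal R.\label{c2}
\end{align}
Both $[\Box,Z]$ and $\mathcal E$ commute with functions of $\sigma$.

Let $W'(s)=s+\sqrt{1+s^2}$. One checks that $0<W''\leq2W'^2$, $|W'''|\leq CW''^{3/2}$ and $|W''''|\leq CW''^2$. For $0<\epsilon<1$, and $N$ large depending only on $n$, put
\[ \Phi=N\Big(\sigma+W\big(\tfrac{\sigma-1}\epsilon\big)-W\big(-\tfrac1\epsilon\big)\Big),\qquad a=\Phi',\quad b=\Phi'', \]
where primes denote derivatives in $\sigma$. Uniformly in $\epsilon$,
\begin{equation}\label{w}
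a\geq N,\qquad0<b\leq2a^2/N,\qquad|b'|\leq CN^{-1/2}b^{3/2},\qquad|b''|\leq CN^{-1}b^2.
\end{equation}
The weight is non-negative. As $\epsilon\to0$, it stays bounded for $\sigma\leq1/2$ and tends to $+\infty$ for $\sigma>1$. We introduce
\[ \cA=e^\Phi\Delta e^{-\Phi},\qquad\cB=e^\Phi\Box e^{-\Phi}=\Box-2aZ,\qquad\cB^*=\Box+2aZ. \]

\subsection{The a priori estimate}

In the next three lemmas $v,w\in C_c^\infty(\cT)$, and the constants do not depend on $\epsilon$.

\begin{lemma}\label{lA}
We have
\begin{gather*}
\|\cA v\|^2\geq32n(1-C/N)\|av\|^2,\qquad\|a^{1/2}\nabla v\|\leq C\|\cA v\|,\\
\|a^{-1}[\cA,a]v\|\leq CN^{-1/2}\|\cA v\|.
\end{gather*}
\end{lemma}

\begin{proof}
The usual Carleman identity reads
\begin{equation}\label{car}
\langle[\cA^*,\cA]v,v\rangle=I-2\int(\Delta^2\Phi)v^2,
\end{equation}
where $I=8\int\Hess\Phi(\nabla v,\nabla v)+\Hess\Phi(\nabla\Phi,\nabla\Phi)v^2$ and $\Hess\Phi=a\Hess\sigma+b\,d\sigma^2$. Since $\Hess\sigma\geq0$,
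\[ I\geq-16\int a^2v\Hess\sigma(\nabla\sigma,\nabla v)=16\int\dv(a^2\nabla\sigma)v^2\geq32n\|av\|^2. \]
Also $\Hess\Phi(\nabla\Phi,\nabla\Phi)=8a^3\sigma+16a^2b\sigma^2$, so that
\[ I\geq c\int(a^2+a^3\sigma+a^2b\sigma^2)v^2+b(Yv)^2. \]
By (\ref{box}) and (\ref{w}),
\[ |\Delta^2\Phi|\leq C(a+b+\sigma|b'|+\sigma^2|b''|)\leq CN^{-1}(a^2+a^2b\sigma^2). \]
Hence $\|\cA v\|^2\geq(1-C/N)I$, which gives the first inequality. The other two follow from the lower bound on $I$, from $|\Delta a|\leq CN^{-1}a^2(1+\sigma b^{1/2})$, and from the identities
\begin{gather*}
\int a|\nabla v|^2=-\langle\cA v,av\rangle+\int\big(\tfrac12\Delta a+4a^3\sigma+4ab\sigma\big)v^2,\\
[\cA,a]v=2bYv-8ab\sigma v+(\Delta a)v.\qedhere
\end{gather*}
\end{proof}

\begin{lemma}\label{lB}
If $\rho_0$ is small, then
\[ \|\cB w\|^2\geq\|\cB^*w\|^2+c\int a\rho^2\big(w^2+\sigma|\nabla^\perp w|^2\big). \]
In particular $2\|aZw\|\leq\|\cB w\|$.
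\end{lemma}

\begin{proof}
Since $[\Box,a]=2bZ$, we have $[\cB^*,\cB]=-8bZ^2-4a[\Box,Z]$. By (\ref{hess}), (\ref{box}) and (\ref{c1}),
\[ \langle[\cB^*,\cB]w,w\rangle\geq\int a\big(8|\nabla_xw+\nabla_yw|^2+c\rho^2\sigma|\nabla^\perp w|^2-C\rho^{5/2}w^2\big). \]
The vector field $\hat\Xi=(\Xi(y),\Xi(y))$ on $\cT$ annihilates $\sigma$. Its divergence is $\dv\Xi(y)+O(\rho^{7/4}|\Xi|)$, which is at least $|\Xi|^2+\rho^2/2$. On the other hand,
\[ \int aw^2\dv\hat\Xi=-2\int aw\,\hat\Xi w\leq\int a|\Xi|^2w^2+\int a|\nabla_xw+\nabla_yw|^2. \]
Thus $\int a|\nabla_xw+\nabla_yw|^2\geq\frac12\int a\rho^2w^2$, and the term in $\rho^{5/2}$ is absorbed. The last assertion follows from $4aZ=\cB^*-\cB$.
\end{proof}

Let $\cA_q=e^\Phi(P_x+P_y)e^{-\Phi}$, $\cB_q=e^\Phi(P_x-P_y)e^{-\Phi}$ and
\[ \cQ(v,w)=\|\cA_qv+\cB_qw\|^2+\|\cB_q^*v-\cA_q^*w\|^2. \]

\begin{lemma}\label{lQ}
For $N$ large and $\rho_0$ small,
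\[ \cQ(v,w)\geq c\big(\|\cA v\|^2+\|\cB w\|^2+\|\cA^*w\|^2\big)\geq c'\big(\|v\|^2+\|\rho w\|^2\big). \]
\end{lemma}

\begin{proof}
The second inequality follows from Lemmas \ref{lA} and \ref{lB}. It shows that the terms containing $q=O(\rho^{7/4})$ can be absorbed, so we may take $q=0$. Then
\[ \cQ=\|\cA v\|^2+\|\cB w\|^2+\|\cB^*v\|^2+\|\cA^*w\|^2+2\langle[\cA^*,\cB]w,v\rangle. \]
We have $[\cA^*,\cB^*]=0$, $\cB=\cB^*-4aZ$ and, by (\ref{c2}), $[\cA^*,Z]=2\cB^*+\mathcal E$. Therefore
\[ \langle[\cA^*,\cB]w,v\rangle=-8\langle\cB^*w,av\rangle-4\langle\mathcal Ew,av\rangle+4\langle aZw,a^{-1}[\cA,a]v\rangle. \]
The middle term is bounded by $C\int a(\rho^{7/4}\sigma|\nabla^\perp w||\nabla v|+\rho^{5/2}|w||v|)$. The two previous lemmas now give
\[ |\langle[\cA^*,\cB]w,v\rangle|\leq\Big(\sqrt{2/n}+C\rho_0^{3/4}+CN^{-1/2}\Big)\|\cA v\|\,\|\cB w\|. \]
Since $n\geq3$, the factor is less than $1$ for $N$ large and $\rho_0$ small.
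\end{proof}

\subsection{Proof of Proposition \ref{key}}

Let $F=(v,w)$ be the projection of $\frac12e^\Phi(K_1+K_2,K_1-K_2)$ onto the orthogonal complement of $\{(\cB_q\phi,-\cA_q\phi):\phi\in C_c^\infty(\cT)\}$. Since $\cA_q$ and $\cB_q$ commute,
\begin{equation}\label{sys}
\cA_qv+\cB_qw=e^\Phi h,\qquad\cB_q^*v-\cA_q^*w=0\qquad\textrm{in }\cT.
\end{equation}
The function $K'=e^{-\Phi}(v-w)$ differs from $K_2$ by an element of the closure of $P_xC_c^\infty(\cT)$. Moreover $\|F\|$ stays bounded as $\epsilon\to0$. The system (\ref{sys}) is elliptic and $X$ has bounded geometry. So $\zeta(\sigma)F$ is an $H^2$ limit of test functions whenever $\zeta$ vanishes near $2$, and Lemma \ref{lQ} applies to it.

It remains to show that such a cutoff costs nothing as $\epsilon\to0$. In this paragraph and the next, constants may depend on $X$, $K_1$ and $K_2$, but not on $t=\epsilon^{-2}$. For $5/4\leq\sigma\leq2$, $a$ is comparable to $t$ and $b,b',b''=O(t)$. For an interval $I$ write
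\[ [F]_I^2=\int_{\sigma\in I}t^2|F|^2+|\nabla F|^2, \]
and omit $I$ for the whole tube. We claim that any test pair $(v,w)$ supported in $\{\sigma>5/4\}$ satisfies, for large $t$,
\begin{equation}\label{steep}
[(v,w)]^2\leq Ct^{-1}\cQ(v,w).
\end{equation}
For $v$ this is contained in the proof of Lemma \ref{lA}. Lemma \ref{lB} bounds $\|w\|^2+\|\nabla^\perp w\|^2+\|Zw\|^2$ by $Ct^{-1}\cQ$. The symmetric and skew parts of $\cA^*$ are $\Delta+|\nabla\Phi|^2$ and $2aY+\Delta\Phi$, so (\ref{car}) gives
\[ \|(\Delta+|\nabla\Phi|^2)w\|^2+\|(2aY+\Delta\Phi)w\|^2\leq\|\cA^*w\|^2+Ct[w]^2. \]
The second term controls the missing derivative $Yw$, whence $\|\nabla w\|^2\leq Ct^{-1}(\cQ+[w]^2)$. Pairing $(\Delta+|\nabla\Phi|^2)w$ with $w$ gives the same bound for $t^2\|w\|^2$. This proves (\ref{steep}).

Take intervals $I_0=[3/2,7/4]\Subset I_1\Subset I_2\Subset I_3\Subset(5/4,2)$. The system (\ref{sys}) is homogeneous there. Applying (\ref{steep}) to cutoffs of $F$ gives $[F]_{I_j}^2\leq Ct^{-1}[F]_{I_{j+1}}^2$. Interior elliptic estimates on balls of radius $1/t$ give $[F]_{I_3}\leq Ct\|F\|$. Hence $[F]_{I_0}^2\leq C/t$.

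Finally let $\zeta=1$ for $\sigma\leq3/2$ and $\zeta=0$ for $\sigma\geq7/4$. By Lemma \ref{lQ},
\[ \|\rho\zeta F\|\leq C\|e^\Phi h\|+C[F]_{I_0}\leq C\|h\|+o(1), \]
where $C$ now depends only on $n$. Since $e^{-\Phi}\leq1$, and $e^{-\Phi}\to0$ uniformly for $\sigma\geq3/2$, the Proposition follows by taking $\epsilon$ small.\qed

\section{The interior problem}\label{int}

Let $G$ be the Dirichlet inverse of $P$ on $M$, with symmetric kernel $G(x,y)$. Fix a ball $\omega\Subset M^\circ$ and put $\mathcal S=GC_c^\infty(\omega)$.

\begin{theorem}\label{interior}
Let $Q$ be a differential operator of order at most $m+1$ on $M$. Suppose that $Q$, and $GQu$ for all $u\in\mathcal S$, vanish on a fixed neighbourhood of $\bar\omega$. Then there is a differential operator $D$ of order at most $m$ on $M^\circ$ such that $GQu=Du$ for all $u\in\mathcal S$, and $PD\equiv Q$.
\end{theorem}

The relation $PD\equiv Q$ follows from the first assertion and the next lemma.

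\begin{lemma}\label{ann}
If a differential operator $R$ on an open set $U\subset M^\circ$ annihilates $\mathcal S$, then $R\equiv0$ on $U$.
\end{lemma}

\begin{proof}
By unique continuation in $x$, $R_yG(x,y)=0$ for all $x\neq y$. So $RG$ is local on $U$, and by Peetre's theorem it is a differential operator $R'$. On $C_c^\infty(U)$ we have $R=RGP=R'P$.
\end{proof}

Consider the set of points near which $GQ$ agrees on $\mathcal S$ with a differential operator of order at most $m$. Let $O$ be its component containing $\bar\omega$. A partition of unity gives one such operator $D$ on $O$, vanishing near $\bar\omega$, and $PD-Q=D'P$ there.

Suppose that $O\neq M^\circ$. Then there are a small ball $O_1\subset O$ and a point $p\in\partial O_1\cap\partial O\cap M^\circ$. We shall reach a contradiction by proving that $p\in O$. We need the following conformal metrics.

\begin{lemma}\label{metrics}
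There are a metric $g_1$ conformal to $g$ near $p$, a small $g_1$-geodesic ball $X$ centred at $p$, and a $g_1$-convex function $\varphi$ on $\bar X$, with
\[ \varphi(p)=0,\qquad\{\varphi\geq0\}\setminus\{p\}\subset O_1, \]
such that the following holds. For each $s<0$ there are metrics $g_\mu=e^{2\psi_\mu}g_1$ on $X$, defined for large $\mu$, such that:
\begin{enumerate}
\item $(X,g_\mu)$, with the potential given by (\ref{conf}), satisfies the assumptions of Proposition \ref{key}, with $\rho\geq e^{-C\mu^2}$.
\item On $\{\varphi\leq2s\}$, $g_\mu$ does not depend on $\mu$. The $g_\mu$-distance from $\{\varphi\leq3s\}$ to $\{\varphi\geq2s\}$ is at least $1$.
\item $\psi_\mu\geq c\mu^2$ on $\{\varphi\geq s/2\}$. On compact subsets of $X$, $|\psi_\mu|\leq C\mu^2$ and each derivative of $\psi_\mu$ is polynomially bounded in $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
See Appendix \ref{ap}.
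\end{proof}

\subsection{The kernel}

Let $O'\Subset O$ be connected and contain $\omega$, and let $\chi\in C_c^\infty(O)$ equal $1$ on $O'$. The operator $Q_\chi=Q-P\chi D+\chi D'P$ vanishes on $O'$. For $x\in O'$ and $y\neq x$ put
\[ K(x,y)=\chi(y)D_yG(x,y)+\big(GQ_\chi G(x,\cdot)\big)(y). \]
For $x\in\omega$, this is $\big(GQG(x,\cdot)\big)(y)$. So the second term is a bisolution on $O'\times O'$ which vanishes for $x\in\omega$, and it vanishes on all of $O'\times O'$. We also have
\begin{equation}\label{K}
P_xK=0,\qquad P_yK=Q_yG(x,y).
\end{equation}
By unique continuation in $y$, the definition does not depend on $O'$ or $\chi$. Setting $K=D_yG$ for $y\in O$, we obtain a solution of (\ref{K}) on $(O\times M^\circ)\cup(M^\circ\times O)$ minus the diagonal.

Lemmas \ref{cross} and \ref{hartogs} apply to (\ref{K}) away from the diagonal. Indeed, on $U\times V$ with $\bar U\cap\bar V=\emptyset$, we can subtract the particular solution $\big(G\chi_1QG(x,\cdot)\big)(y)$, where $\chi_1=1$ on $V$ and $\chi_1=0$ near $\bar U$.

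\subsection{Continuation up to the diagonal}

\begin{lemma}\label{diag}
There is a ball $V_1$ around $p$ such that $K$ extends as a solution of (\ref{K}) to $X\times V_1$ minus the diagonal.
\end{lemma}

\begin{proof}
Let $B$ be the closed ball concentric with $X$ of half the radius. By Lemma \ref{cross}, $K$ extends to a neighbourhood of $(X\setminus B)\times V$, where $V\subset B$ is a small closed ball centred at $p$. By the same lemma with the variables exchanged, it extends to a neighbourhood of $V'\times\partial V$ for a smaller open ball $V'\Subset V$ centred at $p$. Choose $s<0$ with $\{\varphi\geq2s\}\subset O_1\cup V'$, and use the corresponding metrics $g_\mu$, with distances $d_\mu$.

For $y_0\in V$, let $r(y_0)$ be the infimum of the $t>0$ such that $K$ continues, from $x$ near $\partial X$, to the product of $\{x\in X:d_\mu(x,y_0)>t\}$ with a neighbourhood of $y_0$. The complement of a $g_\mu$-ball is connected, so these continuations are unique and compatible. The function $r$ is finite and upper semicontinuous, and it vanishes on $O_1$.

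If $y_0\in\partial V\setminus O_1$, then $y_0$ lies in the compact convex set $B\cap\{\varphi\leq2s\}$, and $K$ is already defined for $x$ outside this set and $y$ near $y_0$. The two continuations used here overlap only in $x\in O_1$, where they agree. Since $g_\mu$ does not depend on $\mu$ on this set, $r\leq r_0$ on $\partial V$ with $r_0$ independent of $\mu$.

Suppose that $r$ attains a maximum $t>0$ at an interior point $y_0$ of $V$. Then $K$ is defined on $\{d_\mu>t\}$ for $y$ near $y_0$. By Lemma \ref{hartogs} it extends near every $(x_0,y_0)$ with $d_\mu(x_0,y_0)=t$. The sphere is compact, and the local extensions agree by unique continuation from its exterior. Thus $r(y_0)<t$, a contradiction.

Hence $r\leq r_0$ on $V$ for every large $\mu$. For $\varphi(y_0)>s/2$, the $g_\mu$-ball of radius $r_0$ around $y_0$ shrinks to $y_0$ as $\mu\to\infty$.
\end{proof}

For $y\in V_1$ and a solution $u$ near $y$, put
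\[ Tu(y)=\int P_x(\eta K)(x,y)\,u(x)\,dx, \]
where $\eta=0$ for $x$ near $y$, and $\eta=1$ outside a small neighbourhood of $y$. By Green's formula this does not depend on $\eta$. We claim that
\begin{equation}\label{rep}
K(x,y)=\big(TG(\cdot,x)\big)(y).
\end{equation}
The function $K_0=\eta K-GP_x(\eta K)$, where $G$ acts in $x$, is a solution in $x\in X$ and does not depend on $\eta$. Since $GP$ is the identity on smooth functions vanishing on $\partial M$, we have $P_yK_0=0$, and $K_0=0$ for $y\in O_1$. Hence $K_0=0$, which proves (\ref{rep}).

\subsection{The order of the pole}

\begin{lemma}\label{pole}
There is $k$ such that $|K(x,y)|\leq C|x-y|^{-k}$ for $x,y$ near $p$.
\end{lemma}

\begin{proof}
Let $\theta\in C_c^\infty(V_1)$ equal $1$ near $p$. Choose a new $s<0$ such that $\supp d\theta\cap\{\varphi\geq3s\}\subset O_1$, and use the corresponding metrics $g_\mu$. Let $\eta=\eta_0(d_\mu^2/2)$, where $\eta_0=0$ near $0$ and $\eta_0=1$ on $[1/4,\infty)$. Put
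\[ K_1=\theta(y)\big(\eta Q_yG-P_y(\eta K)\big),\qquad K_2=\theta(y)P_x(\eta K). \]
These are test functions supported in $\{d_\mu^2/2\leq1/4\}$, and
\[ h=P_xK_1+P_yK_2=\theta P_x(\eta Q_yG)+[P_y,\theta]P_x(\eta K). \]
We claim that $|h|\leq e^{C\mu^2}$. The derivatives of $G$ have poles of finite order, and $|x-y|\geq e^{-C\mu^2}$ on $\supp h$. This bounds the first term. It also bounds the second one where $\varphi(y)\geq3s$, because there $K=D_yG$ and $y$ lies in a fixed compact subset of $O_1$. Where $\varphi(y)<3s$, the second term does not depend on $\mu$.

We now apply Proposition \ref{key} in the metric $g_\mu$. Over $\supp\theta$, the factors introduced by (\ref{conf}) and by the volume forms lie between $e^{-C\mu^2}$ and $e^{C\mu^2}$. We obtain a kernel $K'$, supported in $\{d_\mu\leq2\}$, whose $L^2$ norm over $\supp\theta$ is at most $e^{C\mu^2}$. It has the same integral as $K_2$ against any $L^2$ function on this tube annihilated by $P_x$.

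For $y$ in a fixed small ball $V_2$ around $p$, the tube is contained in $\{|x-y|\leq e^{-c\mu^2}\}$. So (\ref{rep}) gives $K(x,y)=\int K'(x',y)G(x',x)\,dx'$ almost everywhere on $\{|x-y|\geq2e^{-c\mu^2}\}$, and
\[ \int_{V_2}\int_{x\in V_1,\ |x-y|\geq2e^{-c\mu^2}}|K(x,y)|^2\,dx\,dy\leq e^{C\mu^2} \]
for all large $\mu$. The right-hand side is a fixed negative power of the radius. Interior estimates for $(P_x+P_y)K=Q_yG$ give the pointwise bound.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{interior}]
Shrinking the support of $1-\eta$ to $y$, we see from Lemma \ref{pole} that $Tu(y)$ depends only on the $(k+2)$-jet of $u$ at $y$. By the equation, it depends only on the derivatives $\partial^\alpha u(y)$ with $|\alpha|\leq k+2$ and $\alpha_n\leq1$.

These derivatives can be prescribed arbitrarily at $p$ by local solutions. Indeed, this is true for polynomial solutions of the principal part frozen at $p$, and these are $C^\infty$ limits of rescaled local solutions. Choose local solutions whose derivatives of this type form a basis at $p$, hence near $p$. Their images under $T$ are smooth. It follows that $T$ is given near $p$ by a differential operator $\tilde D$ with smooth coefficients.

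By (\ref{rep}), $K=\tilde D_yG$ for $x\in O_1\cap X$ and $y$ near $p$. By unique continuation in $x\in O$, the same holds for $x\in\omega$. Thus $GQ=\tilde D$ on $\mathcal S$ near $p$. By Lemma \ref{ann}, $P\tilde D\equiv Q$, and $\tilde D\equiv D$ in $O_1$.

Suppose that $\tilde D$ has order $l>m$. Then $Q$ has order at most $l$, so the trace-free part of the principal symbol of $\tilde D$ is a conformal Killing tensor. It vanishes in $O_1$, hence near $p$ by (CK). We can therefore lower the order of $\tilde D$ modulo $\equiv$. After finitely many steps the order is at most $m$, and $p\in O$. This is the required contradiction.
\end{proof}

\section{Resolution of the inverse problems}\label{res}

Theorems \ref{main} and \ref{lin} are special cases of one statement.

\begin{theorem}\label{gen}
Let $Q$ be a differential operator of order at most $m+1$ on $M$. Let $\mathbf A=(A_{jk})_{0\leq j,k\leq1}$ be a matrix of differential operators on $\partial M$, where $A_{jk}$ has order at most $m+j-k$, and $A_{01}=0$ unless $\Gamma=\partial M$. For $f\in C_c^\infty(\Gamma)$ define $w_f$ by
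\[ Pw_f=Qu_f,\qquad w_f|_{\partial M}=A_{00}f+A_{01}\Lambda f. \]
Assume that $\cC w_f=\mathbf A\,\cC u_f$ on $\Gamma$ for all such $f$. Then there is a differential operator $D$ of order at most $m$ on $M^\circ\cup\Gamma$, unique modulo $\equiv$, with $w_f=Du_f$. It satisfies $PD\equiv Q$ and $\mathbf A_D=\mathbf A$ on $\Gamma$.
\end{theorem}

\subsection{Determination at the boundary}

\begin{lemma}\label{formal}
Near $\Gamma$ there is a differential operator $D_0$ of order at most $m$ such that $\mathbf A_{D_0}=\mathbf A$ on $\Gamma$, and such that $Q-PD_0$ is equal, modulo $\equiv$, to an operator of order at most $m+1$ whose coefficients vanish to infinite order on $\Gamma$.
\end{lemma}

\begin{proof}
Let $t$ be the distance to the boundary, and let dots denote $\partial_t$. Write $P=\partial_t^2+\alpha\partial_t+R$ and $Q\equiv Q_0+Q_1\partial_t$, with $R,Q_0,Q_1$ tangential. The vectors $U=(u_f,\dot u_f)$ and $W=(w_f,\dot w_f)$ satisfy
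\[ \dot U=\mathbf MU,\quad\dot W=\mathbf MW+\mathbf QU,\qquad\mathbf M=\begin{pmatrix}0&1\\-R&-\alpha\end{pmatrix},\quad\mathbf Q=\begin{pmatrix}0&0\\Q_0&Q_1\end{pmatrix}. \]
The equation $\dot{\mathbf D}=[\mathbf M,\mathbf D]+\mathbf Q$, $\mathbf D(0)=\mathbf A$, has a unique formal power series solution in $t$, whose coefficients are differential operators on $\partial M$. It is enough to prove that on $\Gamma$ all the coefficients of $D_{jk}$ have order at most $m+j-k$. Borel's lemma applied to $D_{00}+D_{01}\partial_t$ then gives $D_0$.

We compute modulo smoothing operators. As in \cite{LU}, the Riccati equation $\dot N+N^2+\alpha N+R=0$ has a classical pseudodifferential solution $N_-(t)$ with principal symbol $-|\xi|$. Let $\iota$ replace the homogeneous term $a_j(\xi)$ of degree $j$ of a symbol by $(-1)^ja_j(-\xi)$. By the composition formula, $\iota$ is an algebra automorphism, and it fixes differential operators. So $N_+=\iota N_-$ is a solution with principal symbol $|\xi|$. Put
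\[ \mathbf S=\begin{pmatrix}1&1\\N_-&N_+\end{pmatrix},\qquad\mathbf E=\mathbf S^{-1}\mathbf D\mathbf S,\qquad\mathbf F=\mathbf S^{-1}\mathbf Q\mathbf S. \]
The entries of $\mathbf E(0)$ and $\mathbf F$ have order at most $m$, and
\begin{equation}\label{E}
\dot E_{ij}=N_iE_{ij}-E_{ij}N_j+F_{ij},\qquad i,j\in\{-,+\}.
\end{equation}
We must show that all Taylor coefficients of $\mathbf E$ have order at most $m$. For the diagonal entries this follows by induction, since a commutator with $N_\pm$ does not raise the order. Since $E_{-+}=\iota E_{+-}$, only $E_{+-}$ remains.

As $N_+-N_-$ is elliptic, the equation (\ref{E}) for $E_{+-}$, without initial condition, can be solved term by term on symbols. This gives a smooth family $E^\flat(t)$ of order at most $m-1$. Write $(u_-,u_+)=\mathbf S^{-1}U$ and $(w_-,w_+)=\mathbf S^{-1}W$. By continuity, we may take any $f$ compactly supported in $\Gamma$ in a fixed Sobolev space of large order.

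Both $u_+$ and $w_+-E^\flat u_-$ are smooth for $t>0$, and they are annihilated by $\partial_t-N_+$ up to tangentially smooth terms. This equation is parabolic for decreasing $t$, so both functions are smooth at $t=0$. But at $t=0$, modulo smooth functions, $u_-=f$ and $w_+=E_{+-}(0)f$ on $\Gamma$. Hence $E_{+-}(0)-E^\flat(0)$ is smoothing on $\Gamma$. By (\ref{E}), $E_{+-}$ is then the Taylor series of $E^\flat$.
\end{proof}

\subsection{Proof of Theorems \ref{gen}, \ref{main} and \ref{lin}}

Let $\Gamma_0\Subset\Gamma$ be a small disc. Multiply $D_0$ by a cutoff equal to $1$ near $\bar\Gamma_0$, or near all of $\partial M$ if $\Gamma=\partial M$. We obtain an operator $\tilde Q\equiv Q-PD_0$ on $M$, of order at most $m+1$, which vanishes to infinite order on $\partial M$ near $\bar\Gamma_0$. For $f$ supported in $\bar\Gamma_0$, the function $\tilde w_f=w_f-D_0u_f$ satisfies $P\tilde w_f=\tilde Qu_f$. It vanishes on $\partial M$, and has zero Cauchy data near $\bar\Gamma_0$.

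Enlarge $M$ to a smooth manifold $\tilde M$ by pushing the boundary outward along $\Gamma_0$, and extend $g$ and $q$ smoothly. If the added piece is thin, $P$ remains invertible; let $\tilde G$ be its inverse. Extend $\tilde Q$ by zero, and choose a ball $\omega$ in the added piece. Each $u\in\tilde GC_c^\infty(\omega)$ restricts to some $u_f$ with $f$ supported in $\bar\Gamma_0$, and the extension of $\tilde w_f$ by zero is $\tilde G\tilde Qu$.

Theorem \ref{interior} therefore applies. It gives an operator $D_1$ with $PD_1\equiv\tilde Q$, and $D_1\equiv0$ on the added piece by Lemma \ref{ann}. Hence $D=D_0+D_1$ satisfies $PD\equiv Q$ on $M^\circ\cup\Gamma_0$ and $\mathbf A_D=\mathbf A$ on $\Gamma_0$. For every $f\in C_c^\infty(\Gamma)$, $w_f-Du_f$ is a solution with zero Cauchy data on $\Gamma_0$, so it vanishes.

By Lemma \ref{ann} on $\tilde M$, the identity $w_f=Du_f$ determines $D$ modulo $\equiv$. The operators obtained from different discs can thus be glued by a partition of unity. This proves Theorem \ref{gen}.

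For the first part of Theorem \ref{main}, take $Q=0$ and $\mathbf A=\mathrm{diag}(A,B)$. On $\Gamma$, the principal symbol of $D$ equals that of $A$ modulo $|\xi|_g^2$. The symbol of $A$ does not involve the normal component of $\xi$, so it is not divisible by $|\xi|_g^2$ unless it vanishes. The statement on commutation follows from $D_1D_2u_f=u_{A_1A_2f}$ for two such pairs $(A_i,D_i)$, and from uniqueness.

For the second part, the trace is a homomorphism into the matrices preserving the graph of $\Lambda$. It is bijective by Theorem \ref{gen} with $Q=0$ and $\Gamma=\partial M$.

For Theorem \ref{lin}, Green's formula shows that the assumption means $\partial_\nu GQu_f=0$ on $\Gamma$. We apply Theorem \ref{gen} with $\mathbf A=0$.\qed

\subsection{Proof of Theorem \ref{scat}}

Cut $\mathcal N$ along a torus $\{x^1=\mathrm{const}\}$ in each unperturbed end. This gives a compact manifold $M$. By strict domain monotonicity, we may assume that $0$ is not a Dirichlet eigenvalue of $P$ on $M$.

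Let $E$ be an eigenspace of $H$. It has finite dimension, and $S(\lambda)$ preserves $E\oplus E$. By (\ref{sep}), in each end the coefficient of a solution on a joint eigenfunction of $H$ and $L$ solves a radial ODE. It vanishes if its incoming and outgoing coefficients both vanish. Hence the solutions with incoming data in $E\oplus E$ take values in $E$ on every torus of the ends.

The map from incoming data to Dirichlet data on $\partial M$ is injective, so it maps $E\oplus E$ onto itself. It follows that $f\mapsto\partial_1u_f|_{\partial M}$ preserves each $E\oplus E$, and so commutes with $H$. Since $\partial_\nu=\pm g_{11}^{-1/2}\partial_1$, we obtain
\[ \Lambda H=\big(g_{11}^{-1/2}Hg_{11}^{1/2}\big)\Lambda. \]
Theorem \ref{main} gives a symmetry operator $D$ on $M$ with $Du_f=u_{Hf}$. Near $\partial M$, $Hu_f$ is a solution with the same Cauchy data as $u_{Hf}$. So $D\equiv H$ there, and the two operators can be glued. The argument for $L$ is the same, and the extensions commute by Theorem \ref{main}.

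Now let $(\mathcal N,g)=(\mathcal M,g_0)$. Put $\tilde V=g_{11}V$ and $\tilde P=-g_{11}P=A_1+s_{12}L+s_{13}H+\tilde V$. The trace-free part of the principal symbol of $D-H$ is a conformal Killing tensor which vanishes in the ends. By (CK), $D\equiv H+\mathcal Y+c$, with a vector field $\mathcal Y$ and a function $c$ which vanish in the ends. The relation $\tilde PD\equiv0$ becomes
\[ [\tilde V,H]+[\tilde P,\mathcal Y+c]\equiv0. \]
Its second order part says that $\mathcal Y$ is a conformal Killing field, so $\mathcal Y=0$. The remaining operator has order one, and hence is zero. Its coefficient of $\partial_1$ is $-2\partial_1c$, so $c=0$. Thus $[\tilde V,H]=0$, and the ellipticity of $H$ on $\mathbb T^2$ shows that $\tilde V$ depends only on $x^1$.

Conversely, if $\tilde V=\tilde V(x^1)$, the variables separate and $S(\lambda)$ preserves each joint eigenspace of $H$ and $L$.\qed

\appendix
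\section{Proof of Lemma \ref{metrics}}\label{ap}

Let $\varphi_0$ be a defining function of $O_1$, positive inside, and put $\varphi_1=\varphi_0-|y-p|^2$ in local coordinates. For $g_1=e^{2\kappa\varphi_1}g$ we have
\[ \Hess_{g_1}\varphi_1=\Hess_g\varphi_1-2\kappa\,d\varphi_1^2+\kappa|d\varphi_1|_g^2\,g. \]
For large $\kappa$, this is positive on $\ker d\varphi_1$ at $p$. Then $\varphi=e^{\kappa'\varphi_1}-1$ is $g_1$-convex near $p$ for large $\kappa'$.

Let $X$ be the $g_1$-ball of small radius $\delta$ around $p$, and put $\psi_\infty=-\log(\delta^2-d_{g_1}(p,\cdot)^2)$. Computing with $g_1$,
\[ \Hess\psi_\infty\geq\delta^{-2}g_1+d\psi_\infty^2,\qquad c\,e^{2\psi_\infty}\leq1+|d\psi_\infty|^2\leq Ce^{2\psi_\infty}. \]
The metric $g_\infty=e^{2\psi_\infty}g_1$ is conformally compact. Hence it is complete, and its curvature, the potential given by (\ref{conf}) and $\varphi$ are bounded with all their $g_\infty$-derivatives.

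Let $\Theta$ be a smooth convex increasing function with $\Theta(r)=-1/r$ for $r\leq-1$, and affine for $r\geq0$. For a large constant $C_1$ and $\mu\geq1/|s|$, put
\[ \Psi=C_1+\mu\,\Theta\big(\mu(\varphi-s)\big),\qquad\psi_\mu=\Psi+\psi_\infty,\qquad\rho=e^{-\frac{11}{10}\Psi}. \]
We have $\Psi=C_1+1/(s-\varphi)$ for $\varphi\leq s-1/\mu$, and $\Psi\geq\mu$ elsewhere. So the $j$-th derivative of $\Psi$ with respect to $\varphi$ is $O(\Psi^{j+1})$, uniformly in $\mu$ and $C_1$. Properties 2 and 3 and the bound on $\rho$ are clear.

Since $g_\mu=e^{2\Psi}g_\infty$, we have in the metric $g_\mu$
\[ |\nabla^j\mathrm{Rm}|+|\nabla^j\tilde q|\leq C_j\Psi^{C_j}e^{-(2+j)\Psi},\qquad|\nabla\psi_\mu|+|\nabla\log\rho|\leq C\Psi^2e^{-\Psi}. \]
The function $\Psi$ is $g_1$-convex. For a $2$-plane $\pi$, computing the right-hand sides with $g_1$,
\begin{align*}
-e^{2\psi_\mu}\mathrm{sec}_{g_\mu}(\pi)&=-\mathrm{sec}(\pi)+\mathrm{tr}_\pi\Hess\psi_\mu+|d\psi_\mu|_{\pi^\perp}^2\\
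&\geq1+|d\psi_\infty|_\pi^2+|d\psi_\mu|_{\pi^\perp}^2\ \geq\ c\,\Psi^{-4}e^{2\psi_\infty},
\end{align*}
where we used $|d\psi_\mu-d\psi_\infty|\leq C\Psi^2$. Thus $\mathrm{sec}_{g_\mu}\leq-c\Psi^{-4}e^{-2\Psi}$. Finally, the $g_\mu$-gradient $\Xi$ of $\psi_\mu$ satisfies
\[ \dv_{g_\mu}\Xi=e^{-2\psi_\mu}\big(\Delta_{g_1}\psi_\mu+(n-2)|d\psi_\mu|_{g_1}^2\big)\geq|\Xi|_{g_\mu}^2+ce^{-2\Psi}, \]
because $n\geq3$. Since $\Psi\geq C_1$, all the inequalities in (\ref{H}) hold when $C_1$ is large enough.\qed

\end{document}
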